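\documentclass[12pt,a4paper]{article}

\usepackage{amsmath,amsthm,amssymb,a4wide}

\newcommand{\ud}{\mathrm{d}}
\newcommand{\ue}{\mathrm{e}}
\newcommand{\ui}{\mathrm{i}}
\newcommand{\rz}{{\mathbb R}}
\newcommand{\gz}{{\mathbb Z}}
\newcommand{\ez}{{\mathbb E}}
\newcommand{\pz}{{\mathbb P}}
\newcommand{\bK}{{\mathbb K}}
\newcommand{\bL}{{\mathbb L}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\Sine}{\mathrm{Sine}_1}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
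\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\begin{document}

\thispagestyle{empty}
\vspace*{2cm}
\begin{center}
{\LARGE\bf Random matrix statistics for two interacting\\[5mm]
particles on a fixed quantum graph}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vfill

\begin{abstract}
We prove that a singular two-particle interaction can give a single quantum
graph the spectral statistics of the Gaussian orthogonal ensemble. The
interaction acts only when both particles are close to one vertex. It is a
pair potential that is smooth except where both particles sit in the vertex,
and it is defined by a quadratic form with a H\"older continuous weight. The
weight is drawn once from an explicit random model and is then kept fixed. For
almost every choice the local statistics of the high eigenvalues converge to the
$\Sine$ process, and the level spacings follow the Gaudin--Mehta law. Neither an
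average over Hamiltonians nor a limit of large graphs is taken. The result holds
for bosons and for fermions on graphs with commensurate edge lengths, under a
non-degeneracy condition. In the case of an interval it provides a weighted
Laplacian on a triangle whose spectrum has random matrix statistics.
\end{abstract}

\newpage

\section{Introduction}
Quantum graphs became a standard model of quantum chaos when Kottos and
Smilansky \cite{KotSmi99} found that their eigenvalues are correlated much like
those of large random matrices. The conjecture of Bohigas, Giannoni and Schmit
\cite{BGS84} predicts such correlations for the high eigenvalues of an
individual chaotic system. With time reversal symmetry the relevant model is
the Gaussian orthogonal ensemble (GOE). The prediction concerns one operator
and an average over its spectrum, and in this form it has resisted proof, see
\cite{Rud08}.

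For one particle on a fixed graph the agreement is only approximate
\cite{KotSmi99,BarGas00}. The spectrum is governed by a scattering matrix whose
size does not depend on the energy, and exact random matrix statistics are
expected only along sequences of growing graphs \cite{GnuAlt04,BerGnu26}. With
two particles the configuration space is two-dimensional, and the number of
scattering channels grows with the energy. Bolte and Kerner \cite{BK13a,BK13b}
constructed two-particle quantum graphs with singular interactions, with a view
to many-particle quantum chaos (see also \cite{KerMue16}). They proved that the
spectra are discrete and obey a Weyl law. Bolte and Garforth \cite{BolGar17}
computed level spacings numerically for solvable models. This leaves the
question whether an interaction can produce exact random matrix statistics on a
fixed graph.

Rigorous results on random matrix statistics of local operators are of three
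kinds. Some concern sequences of random operators of growing size. Valk\'o and
Vir\'ag \cite{ValVir14} obtained GOE statistics for discrete Schr\"odinger
operators on suitable long boxes with vanishing disorder, and a recent preprint
\cite{OAI26} treats random regular graphs of fixed degree. Others concern
one-dimensional models in which the repulsion exponent is tuned by the coupling
constant \cite{KilSto09,KVV12}; the stochastic Airy operator \cite{RRV11} is a
single operator of this kind. A third group treats smooth statistics on scales
much larger than the level spacing, see \cite{MalOsm26} for graphs and
\cite{Moy26} for manifolds.

Our main result, Theorem~\ref{thm:main}, answers the above question
affirmatively. We construct pair interactions that are localised in an
arbitrarily small neighbourhood of a vertex, and we prove that almost every one
of them leads to GOE statistics at high energies, for any value of the coupling
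constant. To our knowledge these are the first elliptic operators on a compact
configuration space for which such statistics have been proved.

Three limitations should be stated. The edge lengths have to be commensurate.
The interaction is a potential with a point singularity, and not a boundary
condition as in \cite{BK13a}. Finally, the statistics are caused by diffraction
near the singularity, so that we do not prove the conjecture of \cite{BGS84} for
a system with a chaotic classical flow.

The idea of the proof is as follows. The free states with energy near $E$ are
labelled by lattice points close to a circle. For most $E$ their differences
are distinct, apart from trivial coincidences. This is an approximate version of
an observation of Zygmund \cite{Zyg74}. Different matrix elements of the
potential therefore involve different Fourier coefficients, and they are almost
independent. The closest precedent is \cite{ValVir14}, where a non-resonance
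condition likewise converts a diagonal noise into a Gaussian matrix. Here,
however, the potential is fixed and unbounded, and all states outside the energy
window have to be eliminated with an error below the level spacing. What
remains is a matrix of Rosenzweig--Porter type \cite{RosPor60}. Its statistics
are derived from the theorem of Landon, Sosoe and Yau \cite{LSY19} on Dyson
Brownian motion. Different windows again use different Fourier coefficients, and
this turns the average over potentials into an average over energies.

Section~\ref{sec:prelim} describes the graphs and their free eigenfunctions.
The interactions are constructed in Section~\ref{sec:int}. In
Section~\ref{sec:stat} we state and prove the main theorem. Two technical parts
of the proof, on lattice points and on random matrices, are given in the
appendices.

\section{Preliminaries}
\label{sec:prelim}
We use the framework of \cite{BK13a}; for one-particle graphs see also
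\cite{KotSmi99,Kuc04}. We write $x\lesssim y$ for $x=O(y)$, $x\asymp y$ for
two-sided bounds, and $\langle\xi\rangle=1+|\xi|$.

\subsection{One-particle quantum graphs}
Let $\Gamma$ be a compact metric graph with edge lengths $l_e$ and total length
$\cL$. For $F\in H^1(\Gamma)$ let $F_{bv}$ be the vector of its values at the
edge ends, and let $P$ be an orthogonal projector on the space of such vectors.
The Laplacian $-\Delta_1$ is the operator associated with the form
$\int_\Gamma|F'|^2\,\ud x$ on $\{F\in H^1(\Gamma);\ PF_{bv}=0\}$. Kirchhoff,
Neumann and Dirichlet conditions are of this type. We single out an edge $e$, on
which the interaction will take place.

\begin{defn}
The triple $(\Gamma,P,e)$ is {\it admissible} if the edge lengths are
commensurate, $P$ is real, all positive eigenvalues of $-\Delta_1$ are simple,
and none of their eigenfunctions vanishes identically on $e$.
\end{defn}

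From now on the triple is admissible, and the unit of length is chosen such that
all edge lengths are integers.

\begin{lemma}
\label{lem:one}
There is a set $\cK=-\cK\subset\rz$, consisting of $2\cL$ cosets of $2\pi\gz$,
such that the positive eigenvalues are the numbers $k^2$ with $0<k\in\cK$. On
$e$ the normalised real eigenfunction is
$r_k\ue^{\ui kx}+r_{-k}\ue^{-\ui kx}$, where $r_{-k}=\bar r_k$, and $|r_k|>0$
depends only on $k$ modulo $2\pi$. If zero is an eigenvalue, then it is simple,
its eigenfunction is constant on edges, and $0\in\cK$.
\end{lemma}
\begin{proof}
Cut $\Gamma$ into edges of length one. For real $k\neq0$ an eigenfunction $\phi$
with eigenvalue $k^2$ is determined by the vector $\alpha$ of amplitudes of
$\ue^{\ui kx}$ on the $2\cL$ directed edges. The vertex conditions read
$\ue^{\ui k}\mathsf U\alpha=\alpha$, where the bond scattering matrix $\mathsf U$
is built from $1-2P$, is orthogonal, and does not depend on $k$. By
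admissibility its eigenvalues are simple. We set
$\cK=\{k;\ \ue^{-\ui k}\in\operatorname{spec}\mathsf U\}$.

Integrating the edgewise constant function $|\phi'|^2+k^2|\phi|^2$ gives
$\|\phi\|=\|\alpha\|$. Hence $|r_k|$ is the modulus of a component of a unit
eigenvector of $\mathsf U$. A zero mode $\phi$ is constant on edges, and then
$\phi\cos(2\pi x)$ is an eigenfunction with $k=2\pi$. This proves the last
statement.
\end{proof}

The following triples are admissible.
\begin{enumerate}
\item An interval with Dirichlet or Neumann conditions.
\item A star with Kirchhoff conditions at the centre and Neumann conditions at
the leaves, whose edge lengths are rational with distinct $2$-adic valuations.
Such lengths are dense. No two of the numbers $\cos(kl_f)$ vanish together, so
an eigenfunction that vanishes at the centre is zero. This implies
admissibility.
\item Any graph with commensurate lengths that has an Euler trail, for almost
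every real local $P$ with suitable ranks at the vertices. Indeed, admissibility
means that the basis vector of a directed unit edge in $e$ is cyclic for
$\mathsf U$. This is the non-vanishing of a polynomial in $P$, and it holds for
the projector that unfolds the trail into an interval.
\end{enumerate}

\subsection{Two-particle quantum graphs}
The configuration space $D_\Gamma$ is the disjoint union of the rectangles
$D_{ff'}=(0,l_f)\times(0,l_{f'})$. Let $\cH$ be either the bosonic or the
fermionic subspace of $L^2(D_\Gamma)$, and let $H_0=-\Delta_2$ be the lift of
$-\Delta_1$ to $\cH$. Its eigenvalues $E_a$ have the mean density
\begin{equation}
 \rho=\frac{\cL^2}{8\pi}\ ,
\end{equation}
see \cite{BK13a}. The real orthonormal eigenfunctions $\psi_a$ are
(anti-)symmetrised products.

The symmetry group of the square acts on $\bK=\cK\times\cK$. We call its four
axes of reflection the {\it mirrors}. The states $a$ correspond injectively to
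orbits $\cO_a\subset\bK$, with $E_a=|p|^2$ for $p\in\cO_a$. Every orbit off the
mirrors occurs, and has eight points. On $D_{ee}$ we have
\begin{equation}
 \sqrt2\,\psi_a(x)=\sum_{p\in\cO_a}u_p\,\ue^{\ui p\cdot x}\ ,\qquad
 u_{-p}=\bar u_p\ ,\qquad |u_p|\lesssim1\ ,
\end{equation}
and $|u_p|=|r_{p_1}r_{p_2}|$ off the mirrors.

The set $\bK$ consists of $4\cL^2$ cosets $\bL$ of $2\pi\gz^2$, which are
permuted by the group. An orbit $\sigma$ of cosets is called a {\it class}, and
every state belongs to one class. Off the mirrors, $w_a:=|u_p|^2$, $p\in\cO_a$,
is a positive number $w_\sigma$ depending only on the class. With $|\sigma|$ the
number of cosets in $\sigma$ we put $\rho_\sigma=|\sigma|/(32\pi)$. Then
$\sum_\sigma\rho_\sigma=\rho$.

A function $f$ on the triangle $\triangle=\{0<x_1<x_2<1\}\subset D_{ee}$ will
act on $\cH$ by multiplication, after extension by exchange symmetry and by zero.
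With $\hat f(\xi)=\int_\triangle f\,\ue^{-\ui\xi\cdot x}\,\ud x$ its matrix
elements are
\begin{equation}
\label{matel}
 f_{ab}=\langle\psi_a,f\psi_b\rangle
 =\sum_{p\in\cO_a}\sum_{q\in\cO_b}\bar u_pu_q\,\hat f(p-q)\ .
\end{equation}

\subsection{Matrix estimates}
We need two standard tail bounds. A real symmetric $n\times n$ matrix $X$ with
jointly Gaussian centred entries satisfies \cite[Theorem 4.1]{Tro12}
\begin{equation}
\label{tropp}
 \pz\bigl(\|X\|>u\,\|\ez X^2\|^{1/2}\bigr)\leq2n\,\ue^{-u^2/2}\ .
\end{equation}
A polynomial $f$ of degree at most two in Gaussian variables satisfies
\cite[Theorem 6.7]{Jan97}
\begin{equation}
\label{hyper}
 \pz\bigl(|f|>u\,(\ez|f|^2)^{1/2}\bigr)\lesssim\ue^{-c_0u}
\end{equation}
with an absolute constant $c_0>0$.

For a real diagonal matrix $T$ and $B>0$ we set
\begin{equation}
 \Lambda=|T|+B\ ,\qquad\|X\|_B=\|\Lambda^{-1/2}X\Lambda^{-1/2}\|\ .
\end{equation}

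\begin{lemma}
\label{lem:weight}
Let $X$ be real symmetric with $\|X\|_B\leq\frac14$.
\begin{enumerate}
\item[(i)] If $\|(T+X)u\|\leq B\|u\|$, then
$\langle u,\Lambda u\rangle\leq16B\|u\|^2$.
\item[(ii)] If $0<\eta\leq B$, then
$\|\Lambda^{1/2}(T+X-\ui\eta)^{-1}\Lambda^{1/2}\|\leq26B/\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Applying $\Lambda^{-1/2}$ to
$\Lambda u=\operatorname{sgn}(T)\bigl((T+X)u-Xu\bigr)+Bu$ gives
\begin{equation*}
 \|\Lambda^{1/2}u\|\leq2\|\Lambda^{-1/2}(T+X)u\|+2B^{1/2}\|u\|\ ,
\end{equation*}
and hence (i). With $G=(T+X-\ui\eta)^{-1}$ and $u=Gf$ we obtain
$\|\Lambda^{1/2}Gf\|\leq2\|\Lambda^{-1/2}f\|+4B^{1/2}\|Gf\|$. As $G$ is
symmetric, this shows $\|G\Lambda^{1/2}\|=\|\Lambda^{1/2}G\|\leq6B^{1/2}/\eta$.
The same inequality with $\Lambda^{1/2}f$ in place of $f$ then gives (ii).
\end{proof}

\section{Two-particle interactions}
\label{sec:int}
In two dimensions the level spacing is of order one. We therefore want a
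potential whose Fourier coefficients grow slowly with the frequency. We place
its high frequencies closer and closer to one corner of $D_{ee}$.

\subsection{The Hamiltonian}
Fix $\gamma>2$, a real function $0\neq\chi\in C_0^\infty(\triangle)$, and
$0\leq\beta\in C_0^\infty(\frac12,2)$ with $\sum_{n\in\gz}\beta(2^{-n}k)=1$ for
$k>0$. Let $F_n$, $n\geq0$, be independent centred Gaussian fields on $\rz^2$
with covariance
\begin{equation}
 \ez F_n(x)F_n(y)=\frac1{(2\pi)^2}\int_{\rz^2}\ue^{\ui\eta\cdot(x-y)}\,
 \frac{\beta(2^{-n}|\eta|)}{|\eta|^4}\ \ud\eta\ .
\end{equation}
They are smooth, and $F_n$ has the law of $2^{-n}F_0(2^n\,\cdot)$. On $\triangle$
we define
\begin{equation}
\label{defY}
 Y=\sum_{n\geq1}Y_n\ ,\qquad Y_n=n^\gamma\chi_nF_n\ ,\qquad
 \chi_n(x)=n\,\chi(nx)\ ,
\end{equation}
and we extend $Y$ to $D_\Gamma$ as above. The supports of the $Y_n$ shrink to
the corner $x=0$, where both particles are in the initial vertex of $e$. The
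size of $\chi$ plays the role of a coupling constant.

On the form domain of $H_0$ we consider the quadratic form
\begin{equation}
\label{form}
 Q_Y[\Psi]=\int_{D_\Gamma}|\nabla\Psi|^2\,\ue^{2Y}\ \ud x
\end{equation}
in the (anti-)symmetric subspace of $L^2(D_\Gamma,\ue^{2Y}\ud x)$. The unitary
map $\Psi\mapsto\ue^Y\Psi$ carries the associated operator to an operator $H$ in
$\cH$. Away from the corner it has the vertex conditions of $H_0$ and acts as
\begin{equation}
\label{defH}
 H=-\Delta_2+\Delta Y+|\nabla Y|^2\ .
\end{equation}
This is the usual ground state transformation. It was used to define rough
random potentials in \cite{HaiLab15}.

To study energies of order $K^2$, where $K=2^J$ and $J$ is a large integer, we
let $H^J$ be the operator obtained from $Y^J=\sum_{n\leq3J}Y_n$. Thus
\begin{equation}
 H^J=H_0+U\ ,\qquad U=V+Z\ ,\qquad V=\Delta Y^J\ ,\qquad Z=|\nabla Y^J|^2\ ,
\end{equation}
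with $V,Z\in C_0^\infty(\triangle)$. Throughout, $J^C$ denotes a power of $J$
whose exponent depends only on $\gamma$ and may change from line to line.

\begin{prop}
\label{prop:H}
Almost surely the following holds. The function $Y$ is smooth away from the
corner and H\"older continuous with every exponent below one. The form
\eqref{form} is closed and non-negative. The spectrum
$\lambda_1\leq\lambda_2\leq\dots$ of $H$ is discrete, and $\lambda_j\sim j/\rho$.
For large $J$ the eigenvalues of $H^J$ satisfy
$|\lambda_j-\lambda_j^J|\leq K^{-5/2}\lambda_j$ for all $j$.
\end{prop}
\begin{proof}
The supremum of $|\partial^\alpha F_0|$ over a unit square has a Gaussian tail.
Scaling and a union bound over $4^n$ squares give, for $|\alpha|\leq2$ and some
$c_1>0$,
\begin{equation}
\label{sup}
 \pz\bigl(\|\partial^\alpha Y_n\|_\infty>u\,n^{\gamma+1}2^{n(|\alpha|-1)}\bigr)
 \lesssim4^n\ue^{-c_1u^2}\ .
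\end{equation}
With $u=n$ the Borel--Cantelli lemma yields H\"older continuity, as well as
$\epsilon_J:=\|Y-Y^J\|_\infty\lesssim J^CK^{-3}$ for large $J$. Away from the
corner the sum \eqref{defY} is locally finite.

As $Y$ is bounded, the form norms of $Q_Y$ and $H_0$ are equivalent. So $Q_Y$ is
closed and the spectrum is discrete. By the min-max principle,
$\ue^{-4\epsilon_J}\lambda_j\leq\lambda_j^J\leq\ue^{4\epsilon_J}\lambda_j$.
Since $H^J$ is a bounded perturbation of $H_0$, this also proves the Weyl law.
\end{proof}

Taking $u=J$ in \eqref{sup} shows that, with probability $1-O(K^{-1})$,
\begin{equation}
\label{supU}
 \|Z\|_\infty\leq J^C\qquad\text{and}\qquad\|U\|_\infty\leq J^CK^3\ .
\end{equation}

\subsection{Fourier coefficients of the potential}
We put
\begin{equation}
 g=J^{2\gamma}\ ,\qquad
 v(k)=\|\chi\|_2^2\sum_{n=1}^{3J}n^{2\gamma}\beta(2^{-n}k)\ .
\end{equation}
Then $0\leq v\lesssim g$ and $|v'(k)|\lesssim g/k$.

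\begin{lemma}
\label{lem:V}
We have $\hat V(0)=0$. The covariance
$\kappa(\xi,\xi')=\ez\,\hat V(\xi)\overline{\hat V(\xi')}$ satisfies
\begin{equation}
\label{cov}
 |\kappa(\xi,\xi')|\lesssim J^C\langle\xi-\xi'\rangle^{-3}\ ,\qquad
 \bigl|\kappa(\xi,\xi)-v(|\xi|)\bigr|\lesssim J^C\langle\xi\rangle^{-1}\ ,
\end{equation}
and for $f\in L^2(\triangle)$,
\begin{equation}
\label{covop}
 \ez\Bigl|\int_\triangle Vf\,\ud x\Bigr|^2\lesssim J^C\|f\|_2^2\ .
\end{equation}
The same holds if the sums defining $V$ and $v$ are restricted to any set of
indices $n$.
\end{lemma}
\begin{proof}
Since $\hat V(\xi)=-|\xi|^2\,\widehat{Y^J}(\xi)$,
\begin{equation*}
 \kappa(\xi,\xi')=\sum_n\frac{n^{2\gamma}}{(2\pi)^2}\int
 \frac{|\xi|^2|\xi'|^2}{|\eta|^4}\,\beta(2^{-n}|\eta|)\,
 \hat\chi_n(\xi-\eta)\,\overline{\hat\chi_n(\xi'-\eta)}\ \ud\eta\ .
\end{equation*}
Here $|\eta|\geq1$, so that $|\xi|/|\eta|\leq\langle\xi-\eta\rangle$. Moreover,
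$|\hat\chi_n(\xi)|\lesssim J^C\langle\xi\rangle^{-6}$. This gives the first
bound. For the second one we use $\|\chi_n\|_2=\|\chi\|_2$ and
\begin{equation*}
 \Bigl|\frac{|\xi|^4}{|\eta|^4}\beta(2^{-n}|\eta|)-\beta(2^{-n}|\xi|)\Bigr|
 \lesssim\frac{\langle\xi-\eta\rangle^5}{\langle\xi\rangle}\ .
\end{equation*}
This follows from the mean value theorem if $|\xi-\eta|\leq|\xi|/2$, and from
$\langle\xi\rangle\lesssim\langle\xi-\eta\rangle$ otherwise. Plancherel's theorem
and the Schur test give \eqref{covop}.
\end{proof}

The term $Z$ will matter only through its integral. We define
$\zeta=\ez\bigl(\hat Z(0)\,|\,F_n,\ n\leq J/2\bigr)$.

\begin{lemma}
\label{lem:Z}
We have $\ez|\hat Z(0)-\zeta|\lesssim K^{-1/3}$, and
$\ez|\hat Z(\xi)|\lesssim K^{-1/3}$ for $|\xi|\geq K^{9/10}$. There is a constant
$C_1$ such that, almost surely, $0\leq\zeta\leq C_1gJ$ for all large $J$.
\end{lemma}
\begin{proof}
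Write $Z=\sum Z_{nn'}$ with $Z_{nn'}=\nabla Y_n\cdot\nabla Y_{n'}$. The
covariance of $\nabla Y_n$ at points $x,y$ is
$O(n^C\langle2^n(x-y)\rangle^{-3})$. By Wick's formula,
\begin{equation}
\label{varZ}
 \Var\hat Z_{nn'}(\xi)\lesssim m^C4^{-m}\ ,\qquad m=\max(n,n')\ ,
\end{equation}
uniformly in $\xi$. The mean of $Z_{nn'}$ vanishes for $n\neq n'$. For $n=n'$ it
is $n^{2\gamma}$ times a fixed linear combination of $\chi_n^2$ and
$4^{-n}|\nabla\chi_n|^2$. Its integral is therefore $O(n^{2\gamma})$, and its
Fourier transform is $O(J^C/|\xi|)$.

Now $\hat Z(0)-\zeta$ is the sum of the centred terms with $m>J/2$, so the first
claim follows from \eqref{varZ}. For the second claim it remains to consider the
terms with $m\leq J/2$. An integration by parts gives
$\ez|\hat Z_{nn'}(\xi)|\lesssim J^CK^{1/2}/|\xi|$ for these. Finally,
$\ez\zeta\lesssim gJ$ and $\Var\zeta\leq\Var\hat Z(0)\lesssim1$. Chebyshev's
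inequality and the Borel--Cantelli lemma complete the proof.
\end{proof}

\section{Spectral statistics}
\label{sec:stat}
Let $\Sine$ be the point process of unit density that describes the bulk of the
GOE spectrum. If $\mathcal E(s)$ is the probability that it has no point in
$[0,s]$, the Gaudin--Mehta spacing density is $p_{\rm GOE}=\mathcal E''$, see
\cite{Meh04}. Point configurations are given the vague topology.

\begin{theorem}
\label{thm:main}
Let $(\Gamma,P,e)$ be admissible and let $H$ be the bosonic or fermionic
Hamiltonian defined by \eqref{defY} and \eqref{form}. Then for almost every $Y$
the following holds. For every bounded continuous function $\Phi$ of point
configurations,
\begin{equation}
\label{main1}
 \lim_{\lambda\to\infty}\frac1\lambda\int_0^\lambda
 \Phi\Bigl(\sum_j\delta_{\rho(\lambda_j-E)}\Bigr)\ \ud E=\ez\,\Phi(\Sine)\ .
\end{equation}
Moreover, for every $s>0$,
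\begin{equation}
\label{main2}
 \lim_{n\to\infty}\frac1n\,\#\{j\leq n;\ \rho(\lambda_{j+1}-\lambda_j)\leq s\}
 =\int_0^sp_{\rm GOE}(t)\ \ud t\ .
\end{equation}
\end{theorem}

\begin{rem}
For two fermions on a Dirichlet interval, $H$ is the weighted Laplacian
$-\ue^{-2Y}\nabla\cdot\ue^{2Y}\nabla$ on a right isosceles triangle with
Dirichlet conditions. In this case a singular interaction is necessary. With a
bounded potential the eigenvalues stay within a bounded distance of the numbers
$\pi^2(m^2+n^2)/\cL^2$. As the sums of two squares have density zero, the limit
in \eqref{main1} is then the empty configuration.
\end{rem}

In the proof we use the scales
\begin{equation}
 \ell=J^\delta\ ,\qquad W=J^\nu\ ,\qquad R=K\ue^{-\sqrt J}\ .
\end{equation}
Here $0<\delta\leq\frac12$ is fixed with $5\delta<2\gamma-4$, and
$\nu\geq52+2\gamma$ is a large constant. It will be chosen in
Proposition~\ref{prop:red}. The exponents in the bounds $J^C$ do not depend on
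$\nu$.

\subsection{Energy shells}
Let $\bK(E,r)=\{p\in\bK;\ ||p|^2-E|\leq r\}$. The following properties of these
shells are proved in Appendix~\ref{app:A}.

\begin{prop}
\label{prop:good}
There are sets $\cG_J\subset[K^2,4K^2]$ of measure $3K^2-o(K^2)$ such that,
uniformly for $E\in\cG_J$:
\begin{enumerate}
\item[(G1)] The set $\bK(E,W^{10})$ does not meet the mirrors, and its points
have mutual distances at least $R$.
\item[(G2)] $\#\bK(E,r)\lesssim r$ for all $r\geq g$.
\item[(G3)] For every coset $\bL\subset\bK$ and every interval
$I\subset[E-gJ\ell,E+gJ\ell]$,
\begin{equation*}
 \#\{p\in\bL;\ |p|^2\in I\}=\frac{|I|}{4\pi}+O\Bigl(\frac{|I|+g}{\ell}\Bigr)\ .
\end{equation*}
\item[(G4)] For every coset $\bL\subset\bK$ there is a number $f_\bL(E)$ such
that for all $p\in\bK(E,W)$,
\begin{equation*}
 \sum_{q\in\bL\setminus\bK(E,W)}\frac{v(|p-q|)}{|q|^2-E}=f_\bL(E)+O(g/J)\ .
\end{equation*}
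\end{enumerate}
\end{prop}

We call $E'$ {\it separated} from $E$ if $|(p-q)-(p'-q')|\geq K^{1/4}$ for all
$p\neq q$ in $\bK(E,W)$ and all $p',q'$ in $\bK(E',W)$.

\begin{lemma}
\label{lem:sidon}
Let $E\in\cG_J$.
\begin{enumerate}
\item[(i)] If $p_1,\dots,p_4\in\bK(E,W^{10})$ do not cancel in pairs, then
$|p_1+\dots+p_4|\geq K^{1/2}$.
\item[(ii)] The energies $E'\in[K^2,4K^2]$ that are not separated from $E$ form
a set of measure $O(W^3K^{3/2})$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The shell is invariant under $p\mapsto-p$. By (G1) a sum of two of its points
is therefore zero or has length at least $R$. This settles the case where two
of $p_1,p_2,p_3$ cancel. Otherwise regard $z_i=p_i/|p_i|$ as complex numbers of
modulus one. Then
\begin{equation*}
 (R/K)^3\lesssim|(z_1+z_2)(z_2+z_3)(z_3+z_1)|=\bigl||z_1+z_2+z_3|^2-1\bigr|
 \leq4\,|z_1+\dots+z_4|\ .
\end{equation*}
The claim follows because $p_i=\sqrt E\,z_i+O(W^{10}/K)$.

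(ii) By (G1) and (G2) there are $O(W^2K^{1/2})$ possible values of $\xi=p'-q'$,
all with $|\xi|\geq R/2$. The condition $|\xi\cdot(2p'-\xi)|\leq2W$ confines $p'$
to a strip of width less than one. This leaves $O(K)$ points $p'$, and each of
them determines $E'$ up to $W$.
\end{proof}

\subsection{Reduction to a finite matrix}
Fix $E\in\cG_J$. Let $T=\diag(E_a-E)$ and $S=\{a;\ |T_a|\leq W\}$, so that
$|S|\lesssim W$. We denote by $X_E$ the matrix of
$\sum_{J/2<n\leq3J}\Delta Y_n$ between the states in $S$. It is independent of
$\zeta$.

Two spectra are called {\it $\epsilon$-close} if there is a partial matching
between them that moves points by at most $\epsilon$ and includes all points of
either spectrum in $[-1/\epsilon,1/\epsilon]$.

\begin{prop}
\label{prop:red}
Let $\nu$ be large enough. For $E\in\cG_J$ there are deterministic numbers
$b_\sigma=O(gJ)$, and $b_a=b_\sigma+O(g/J)$ for $a\in S$ of class $\sigma$, with
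the following property. With probability $1-O(K^{-1/4})$ the spectrum of
$H^J-E$ is $3/J$-close to that of
\begin{equation}
\label{defA}
 A_E=\diag(T_a-b_a+8w_a\zeta)_{a\in S}+X_E\ .
\end{equation}
\end{prop}
\begin{proof}
We work on the event \eqref{supU} and discard further events of probability
$O(K^{-1/4})$ along the way.

{\it Step 1: Very high energies.} Let $\Pi$ project to the states with
$E_c\leq K^{10}$. The off-diagonal part of $H^J$ with respect to $\Pi$ is
bounded below by $-K^{-1}\Pi-K\|U\|_\infty^2(1-\Pi)$, and
$K\|U\|_\infty^2=o(K^{10})$. By the min-max principle, compressing $H^J$ to the
range of $\Pi$ moves the eigenvalues below $5K^2$ by at most $K^{-1}$. From now on
$T+U$ denotes this compression of $H^J-E$, and $S'$ is the set of its indices
outside $S$. By (G2), for $B\geq g$,
\begin{equation}
\label{sums}
 \tr\Lambda^{-1}\lesssim J\ ,\qquad\sum_{c\in S'}|T_c|^{-1}\lesssim J\ ,\qquad
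 \sum_{c\in S'}T_c^{-2}\lesssim W^{-1}\ .
\end{equation}
The $\psi_c$ are uniformly bounded on $\triangle$, so \eqref{covop} gives
\begin{equation*}
 \ez\langle f,V\Lambda^{-1}Vf\rangle
 =\sum_c\Lambda_c^{-1}\,\ez|\langle\psi_c,Vf\rangle|^2\lesssim J^C\|f\|^2\ .
\end{equation*}
We apply \eqref{tropp} with $u=J$ to $\Lambda^{-1/2}V\Lambda^{-1/2}$, and use
\eqref{supU} for $Z$. For each given $B\geq g$ we obtain, with probability
$1-O(K^{-1})$,
\begin{equation}
\label{UB}
 \|U\|_B\lesssim J^CB^{-1/2}\ .
\end{equation}

{\it Step 2: The Schur complement.} For $|x|\leq J$ let
\begin{equation*}
 \Sigma(x)=U_{SS'}(T_{S'}+U_{S'S'}-x)^{-1}U_{S'S}\ .
\end{equation*}
By \eqref{UB} with $B=W$, and for large $\nu$, the inverse exists and equals
\begin{equation*}
 |T_{S'}|^{-1/2}\bigl(\operatorname{sgn}T_{S'}+O(J^CW^{-1/2})\bigr)
 |T_{S'}|^{-1/2}\ ,
\end{equation*}
where the error is in operator norm. The columns of $|T_{S'}|^{-1/2}Z_{S'S}$
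have norm $O(J^CW^{-1/2})$. Those of $|T_{S'}|^{-1/2}V_{S'S}$ have norm
$O(J^C)$, by \eqref{covop}, \eqref{sums} and \eqref{hyper} with $u=J^2$. Hence,
uniformly in $x$,
\begin{equation*}
 \Sigma(x)_{ab}=\sum_{c\in S'}\frac{V_{ac}V_{bc}}{T_c}+O(J^CW^{-1/2})\ .
\end{equation*}
By \eqref{covop} the Gaussian vectors $(V_{ac})_c$ have covariance matrices of
norm $O(J^C)$. Wick's formula therefore bounds the variance of the last sum by
$O(J^C\sum_{S'}T_c^{-2})=O(J^C/W)$. Let $\bar\Sigma_{ab}$ be its mean. Using
\eqref{hyper} again,
\begin{equation}
\label{Sigma}
 \Sigma(x)_{ab}=\bar\Sigma_{ab}+O(J^CW^{-1/2})\qquad\text{for all }a,b\in S\ .
\end{equation}

{\it Step 3: The mean.} By \eqref{matel},
\begin{equation*}
 \bar\Sigma_{ab}=\sum_{c\in S'}\frac1{T_c}\sum_{p\in\cO_a,\ p'\in\cO_b}\
 \sum_{q,q'\in\cO_c}\bar u_pu_qu_{p'}\bar u_{q'}\,\kappa(p-q,p'-q')\ .
\end{equation*}
A straight line contains $O(\sqrt r)$ points of $\bK(E,r)$ when $r\geq1$. Hence
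\begin{equation}
\label{line}
 \sum_{q\in\bK\setminus\bK(E,r)\text{ on a line}}\bigl||q|^2-E\bigr|^{-1}
 \lesssim r^{-1/2}\ .
\end{equation}
In particular, the terms on the mirrors may be omitted or added at the cost of
$O(J^CW^{-1/2})$.

Consider the terms with $(p,q)\neq(p',q')$, and let $\theta=p-p'-q+q'$. Those
with $|\theta|\geq W$ contribute $O(J^C/W)$, by \eqref{cov} and \eqref{sums}.
Suppose that $|\theta|<W$. Since $c\notin S$, the vectors $p,-p',-q,q'$ do not
cancel in pairs. Lemma~\ref{lem:sidon} thus implies $|T_c|>W^{10}$. Also
$q'\neq q$, by (G1). So $q'=\tau q$ for a non-trivial symmetry $\tau$, and
$|(1-\tau)q-(p-p')|<W$. For given $p,p',\tau$ this confines $q$ to $O(W)$ lines
parallel to a mirror. By \eqref{line} these terms contribute $O(J^CW^{-4})$.

The terms with $(p,q)=(p',q')$ occur only for $a=b$. In them we replace
$\kappa(p-q,p-q)$ by $v(|p-q|)$. For $|p-q|\geq W$ the total error is
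$O(J^C/W)$, by \eqref{cov}. The remaining $O(W^2)$ points $q$ have
$|T_c|>W^{10}$, by (G1), and are negligible. As $|u_q|^2$ is constant on cosets
off the mirrors, (G4) and \eqref{sums} show that $b_a:=\bar\Sigma_{aa}$ has the
asserted form. For $a\neq b$ we have found $\bar\Sigma_{ab}=O(J^CW^{-1/2})$.

{\it Step 4: The block on the shell.} The non-zero frequencies in \eqref{matel}
have length at least $R$ when $a,b\in S$. By Lemma~\ref{lem:V}, the part of
$V_{ab}$ with $n\leq J/2$ has variance $O(J^C/R)$. By Lemma~\ref{lem:Z},
$\ez|Z_{ab}-8w_a\zeta\delta_{ab}|\lesssim K^{-1/3}$. Markov's inequality shows
that, with probability $1-O(K^{-1/4})$, all these quantities are at most
$W^{-1/2}$. Together with \eqref{Sigma} this gives
\begin{equation}
\label{Xi}
 T_S+U_{SS}-\Sigma(x)=A_E+\Xi(x)\ ,\qquad\Xi(x)_{ab}=O(J^CW^{-1/2})\ .
\end{equation}
Estimating by the Hilbert--Schmidt norm and using \eqref{sums}, we get
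$\|\Xi(x)\|_B\lesssim J^CW^{-1/2}$ for $B\geq g$. In the same way
$\|A_E-T_S\|_B\lesssim\|U\|_B+gJ/B+JW^{-1/2}$. By \eqref{UB} we can fix a power
$B\geq g$ of $J$, independent of $\nu$, such that $\|A_E-T_S\|_B\leq\frac18$.

{\it Step 5: Comparison of eigenvalues.} For $0\leq t\leq1$ let
\begin{equation*}
 M_t=\begin{pmatrix}A_E+t^2(T_S+U_{SS}-A_E)&t\,U_{SS'}\\
 t\,U_{S'S}&T_{S'}+U_{S'S'}\end{pmatrix}\ .
\end{equation*}
Then $M_1=T+U$. By Step 2, the spectrum of $M_0$ in $[-J,J]$ is that of $A_E$.
Let $x(t)\in[-J,J]$ be an analytic branch of eigenvalues, with normalised
eigenvector $(\phi,\phi')$. Eliminating $\phi'$ and using the Hellmann--Feynman
formula, we find
\begin{equation*}
 \bigl(A_E+t^2\Xi(x)\bigr)\phi=x\phi\ ,\qquad
 \frac{\ud x}{\ud t}=2t\,\langle\phi,\Xi(x)\phi\rangle\ .
\end{equation*}
Lemma~\ref{lem:weight}(i) gives $\langle\phi,\Lambda\phi\rangle\leq16B$. Hence
$|\ud x/\ud t|\leq32B\|\Xi(x)\|_B\lesssim J^CW^{-1/2}$. This is at most $1/J$
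when $\nu$ is large enough. Following the branches from $t=0$ to $t=1$ provides
the matching.
\end{proof}

The entries of $X_E$ are essentially independent, within one shell and between
different shells.

\begin{lemma}
\label{lem:indep}
Let $E\in\cG_J$. Then $\Var(X_E)_{aa}\asymp g$, and for $a\neq b$,
\begin{equation}
\label{varX}
 \Var(X_E)_{ab}=64\|\chi\|_2^2\,w_aw_b\,g\,\bigl(1+O(J^{-1/2})\bigr)\ .
\end{equation}
Let $E'\in\cG_J$ be separated from $E$. Then the joint law of the entries of
$X_E$ and $X_{E'}$ on and above the diagonal is within $O(K^{-1/2})$, in total
variation, of the product of its one-dimensional marginals.
\end{lemma}
\begin{proof}
The covariance of two entries is a sum of boundedly many terms
\begin{equation*}
 \bar u_pu_qu_{p'}\bar u_{q'}\,\kappa(p-q,p'-q')\ ,\qquad p\neq q\ ,\quad
 p'\neq q'\ ,
\end{equation*}
where $\kappa$ is now formed with the indices $n>J/2$. Consider one shell first.
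By Lemma~\ref{lem:sidon} and \eqref{cov}, such a term is $O(J^CK^{-3/2})$ unless
$(p',q')$ equals $(p,q)$ or $(-q,-p)$. In these cases the two entries coincide,
and the term is $w_aw_bv(|p-q|)+o(1)$. For $a\neq b$ there are $64$ such terms.
Since $v(k)=\|\chi\|_2^2\,g\,(1+O(J^{-1/2}))$ for $R\leq k\leq5K$, the variances
are as stated.

Between the two shells all terms are $O(J^CK^{-3/4})$. The correlation matrix of
the $O(W^2)$ entries therefore differs from the identity by $O(K^{-1/2})$ in
Hilbert--Schmidt norm. The relative entropy of the two Gaussian laws is then
$O(K^{-1})$, and Pinsker's inequality applies.
\end{proof}

\subsection{Proof of the main theorem}
The last ingredient concerns matrices with independent entries. We prove it in
Appendix~\ref{app:B}.

\begin{theorem}
\label{thm:RP}
Fix finitely many classes $\sigma$ and numbers $\rho_\sigma>0$,
$s_{\sigma\sigma'}>0$, and let $\rho=\sum\rho_\sigma$. Let $\ell\to\infty$ and
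let $g\geq\ell^8$ be a fixed power of $\ell$. Let $A=d+X$ be a real symmetric
matrix of size at most $\ell^{O(1)}$, whose indices are divided into the
classes. Suppose that $d$ is deterministic and diagonal, that the $X_{ab}$,
$a\leq b$, are independent centred Gaussian variables, and that
\begin{enumerate}
\item[(a)] $\Var X_{aa}\asymp g$, and
$\Var X_{ab}=g\,(s_{\sigma\sigma'}+O(1/\ell))$ for $a\in\sigma$, $b\in\sigma'$,
$a\neq b$;
\item[(b)] $\#\{a;\ |d_a|\leq r\}\lesssim r$ for $r\geq g$;
\item[(c)] $\#\{a\in\sigma;\ d_a\in I\}=\rho_\sigma|I|+O((|I|+g)/\ell)$ for all
intervals $I\subset[-g\ell,g\ell]$.
\end{enumerate}
Then the eigenvalue process of $\rho A$ converges in law to $\Sine$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $f\geq0$ be continuous with compact support. Put
$\Phi_f(M)=\exp(-\tr f(\rho M))$, and let $\Phi_f^*$ be the expectation of the
corresponding function of $\Sine$. For $E\in\cG_J$ and a fixed value of $\zeta$,
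let $m_E(\zeta)$ be the expectation of $\Phi_f(A_E)$ when the entries of $X_E$
are replaced by independent Gaussian variables with the same variances.

Suppose that $0\leq\zeta\leq C_1gJ$. The diagonal term in \eqref{defA} then
differs from $T_a$ by a shift of size $O(gJ)$ that depends only on the class, up
to an error $O(g/J)$. Hence (c) follows from (G3), as each state accounts for
eight points. Condition (b) follows from (G3) for $r\leq gJ$ and from (G2) for
larger $r$. Condition (a) is contained in Lemma~\ref{lem:indep}.
Theorem~\ref{thm:RP} applies to every sequence of such $E$ and $\zeta$, and
therefore $m_E(\zeta)\to\Phi_f^*$ uniformly.

Fix $y\in[1,4]$ and let $\cG=\cG_J\cap[K^2,yK^2]$. We condition on $\zeta$ and use
Lemma~\ref{lem:indep} for separated pairs of energies, and
Lemma~\ref{lem:sidon}(ii) for all other pairs. This gives
\begin{equation*}
 \ez\,\Bigl|K^{-2}\int_\cG\bigl(\Phi_f(A_E)-m_E(\zeta)\bigr)\,\ud E\Bigr|^2
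 \lesssim W^3K^{-1/2}\ .
\end{equation*}
The bound is summable in $J$. With Lemma~\ref{lem:Z} we conclude that, almost
surely,
\begin{equation}
\label{Alimit}
 K^{-2}\int_\cG\Phi_f(A_E)\ \ud E\longrightarrow(y-1)\,\Phi_f^*\ .
\end{equation}

The set of $E\in\cG_J$ for which the conclusion of Proposition~\ref{prop:red}
fails has expected measure $O(K^{7/4})$. Almost surely its measure is therefore
$o(K^2)$. For the other $E\in\cG_J$ the spectra of $H-E$ and $A_E$ are
$o(1)$-close, by Proposition~\ref{prop:H}. Let $f^+(x)$ and $f^-(x)$ be the
maximum and the minimum of $f$ on $[x-\epsilon,x+\epsilon]$. For these $E$ and
large $J$,
\begin{equation*}
 \Phi_{f^+}(A_E)\leq\Phi_f(H-E)\leq\Phi_{f^-}(A_E)\ .
\end{equation*}
We apply \eqref{Alimit} to $f^\pm$ and let $\epsilon\to0$ along a sequence. Almost
surely,
\begin{equation*}
 K^{-2}\int_{K^2}^{yK^2}\Phi_f(H-E)\ \ud E\longrightarrow(y-1)\,\Phi_f^*\ .
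\end{equation*}
This holds simultaneously for all rational $y$, and hence uniformly in $y$.
Summation over $J$ proves \eqref{main1} for $\Phi_f$. By approximation from
above and below, countably many $f$ suffice to obtain it for all $f$. Convergence
of Laplace functionals implies convergence in law, which is \eqref{main1}.

Finally, let $s_j=\rho(\lambda_{j+1}-\lambda_j)$. The absence of points in
$[0,s]$ is a continuity event for $\Sine$. Taking $\lambda=\lambda_n\sim n/\rho$
in \eqref{main1} we thus obtain
\begin{equation*}
 \frac1n\sum_{j<n}\max(s_j-s,0)\longrightarrow\mathcal E(s)\ ,\qquad s>0\ .
\end{equation*}
The functions on the left are convex in $s$, so their one-sided derivatives
converge to $\mathcal E'(s)=-\int_s^\infty p_{\rm GOE}(t)\,\ud t$. This is
\eqref{main2}.
\end{proof}

\begin{appendix}

\section{Lattice points in thin annuli}
\label{app:A}
The proof of Proposition~\ref{prop:good} rests on a mean square estimate, which
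we obtain by Weyl's method.

\begin{lemma}
\label{lem:ms}
Let $\bL$ be a coset of $2\pi\gz^2$, let $N\geq2$, and let $Q\subset[-N,N]^2$ be a
rectangle with sides parallel to the axes. Let $h\in L^1(\rz)\cap L^2(\rz)$
satisfy $|\hat h(t)|\lesssim\min(1,(r|t|)^{-1})$, where $1\leq r\leq N$. Then
\begin{equation}
 \int_\rz\Bigl|\sum_{q\in\bL\cap Q}h(|q|^2-E)
 -\int_Qh(|q|^2-E)\,\frac{\ud q}{(2\pi)^2}\Bigr|^2\ud E
 \lesssim\frac{N^2\log^3N}{r}\ .
\end{equation}
\end{lemma}
\begin{proof}
By Plancherel's theorem the left-hand side is bounded by a constant times
\begin{equation*}
 \int\min\bigl(1,(rt)^{-2}\bigr)\,|\theta_1\theta_2-I_1I_2|^2\ \ud t\ .
\end{equation*}
Here $\theta_i(t)=\sum\ue^{\ui tk^2}$ is summed over the points of a coset of
$2\pi\gz$ in the $i$-th side of $Q$, and
$I_i(t)=\int\ue^{\ui tk^2}\,\ud k/2\pi$ is taken over that side. We have
$|I_i|\lesssim\min(N,|t|^{-1/2})$. For $|t|\leq t_0=1/(10N)$, van der Corput's
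lemma \cite[Lemma 4.8]{Tit86} gives $\theta_i=I_i+O(1)$, so this range
contributes $O(\log N)$. For $|t|>t_0$ the term $I_1I_2$ contributes $O(N)$. By a
dyadic decomposition it remains to show
\begin{equation}
\label{weyl}
 \int_{t_0<|t|\leq\tau}|\theta_1\theta_2|^2\,\ud t\lesssim\tau N^2\log^3N\ ,
 \qquad\tau\geq1/N\ .
\end{equation}

Put $s=4\pi t$. Expanding the square and summing geometric series gives
\begin{equation*}
 |\theta_i|^2\lesssim\sum_{|m|\leq N}
 \min\bigl(N,\operatorname{dist}(sm,\gz)^{-1}\bigr)\lesssim M(s)\,N\log N\ ,
\end{equation*}
where $M(s)=\#\{(m,n)\in\gz^2;\ |m|\leq2N,\ |sm-n|\leq1/N\}$. Indeed, an arc of
length $1/N$ in $\rz/\gz$ contains at most $M(s)$ of the points $sm$.

Now $M(s)$ counts the points of the unimodular lattice $\{(m/N,N(sm-n))\}$ in a
fixed box. So $M(s)\lesssim1+1/\mu(s)$, where $\mu(s)$ is the length of a
shortest non-zero vector. If $\mu(s)\leq1$, we may choose this vector with
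$1\leq m\leq N$, and either $(m,n)=(1,0)$ or $1\leq|n|\lesssim m\tau$. The first
case contributes $O(1/N)$ to the integral of $\mu^{-2}$ over $t_0<|t|\leq\tau$.
In the second case each pair contributes at most a constant times
\begin{equation*}
 \int_\rz\frac{\ud s}{(m/N)^2+N^2(sm-n)^2}=\frac\pi{m^2}\ .
\end{equation*}
The integral of $M^2$ is therefore $O(\tau\log N)$, which proves \eqref{weyl}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:good}]
We show that each property fails only on a set of measure $o(K^2)$.

(G1) Let $W'=W^{10}$. The $O(K)$ relevant points on the mirrors exclude a set of
measure $O(KW')$. Let $p\neq p'$ be points of $\bK(E,W')$ at distance less than
$R$. Then $\xi=p-p'$ and $\eta=p+p'$ lie in finitely many cosets of $2\pi\gz^2$,
and
\begin{equation*}
 1\lesssim|\xi|\leq R\ ,\qquad|\eta|\leq5K\ ,\qquad|\xi\cdot\eta|\leq2W'\ .
\end{equation*}
Each such pair excludes energies of measure at most $2W'$.

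For fixed $\xi$ the vector $\eta$ lies in a strip of length $O(K)$ and width
$O(W')$. We cut it into $O(K/R)$ pieces of length $R$. Two solutions in the same
piece and coset differ by $2\pi z$, with $z\in\gz^2$, $|z|\lesssim R$ and
$|\xi\cdot z|\lesssim W'$. For fixed $z$ we take differences of the solutions
$\xi$ in the same way. The number of pairs is thus at most a constant times
\begin{equation*}
 \frac KR\ \#\{z,z'\in\gz^2;\ |z|,|z'|\lesssim R,\ |z\cdot z'|\lesssim W'\}\ .
\end{equation*}
The value $z=0$ gives $O(R^2)$ solutions. A primitive vector $z_0$ has
$O(R/|z_0|)$ non-zero multiples $z$, and for each there are $O(W'R/|z_0|)$
vectors $z'$. Summing over $z_0$ gives $O(W'R^2J)$ solutions. The excluded measure
is $O(KRW'^2J)=o(K^2)$.

(G2) For $r\geq K$ the bound follows by comparing areas. For dyadic $r$ between
$g$ and $2K$ we apply Lemma~\ref{lem:ms} with $Q=[-3K,3K]^2$ and
$h=(2r)^{-1}\mathbf 1_{[-r,r]}$. The integral over $Q$ equals $1/(4\pi)$. By
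Chebyshev's inequality the sum differs from it by more than one only on a set of
measure $O(K^2J^3/r)$. The total is $O(K^2J^3/g)$.

(G3) Cover $[-gJ\ell,gJ\ell]$ by $O(J\ell^2)$ consecutive intervals of length
$g/\ell$, and apply the lemma to their normalised indicator functions. Outside a
set of measure $O(K^2J^4\ell^5/g)=o(K^2)$, all the corresponding counts have
relative error $O(1/\ell)$. A general interval is a union of such intervals, up
to two pieces containing $O(g/\ell)$ points.

(G4) Let $h(u)=u^{-1}\mathbf 1_{|u|>W}$ and
$h_\pm(u)=|u|^{-1}\mathbf 1_{W<\pm u\leq K^3}$. Then
$|\hat h_\pm(t)|\lesssim J\min(1,(W|t|)^{-1})$. Divide $\Omega=[-JK,JK]^2$ into
$4J^{14}$ squares of side $KJ^{-6}$. By Lemma~\ref{lem:ms}, outside a set of
measure $O(K^2J^{51}/W)$, the lattice sum and the integral of $h_\pm(|q|^2-E)$
differ by at most $J^{-15}$ on every square.

Let $p\in\bK(E,W)$ and $p_0=\sqrt E\,p/|p|$. On a square at distance at least
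$KJ^{-3}$ from $p_0$, both $v(|p-q|)$ and $v(|p_0-q|)$ equal one constant up to
$O(gJ^{-3})$. The integral of $|h(|q|^2-E)|$ over $\Omega$ is $O(J)$. Over the
squares closer to $p_0$ it is $O(J^{-2})$, as one sees in polar coordinates.
Therefore
\begin{equation*}
 \sum_{q\in\bL\cap\Omega}v(|p-q|)\,h(|q|^2-E)
 =\int_\Omega v(|p_0-q|)\,h(|q|^2-E)\,\frac{\ud q}{(2\pi)^2}+O(g/J)\ .
\end{equation*}
Outside $\Omega$ we have $v(|p-q|)=v(|q|)+O(gK/|q|)$, the same with $p_0$, and
$h(|q|^2-E)=O(|q|^{-2})$. The sum and the integral over the complement of $\Omega$
are thus independent of $p$ up to $O(g/J)$. The integral over the whole plane is
independent of $p$ by rotation invariance. This proves (G4).
\end{proof}

\section{A universality theorem}
\label{app:B}
Here we prove Theorem~\ref{thm:RP}. Let $\Theta$ be an $N\times N$ GOE matrix with
$\Var\Theta_{ab}=1+\delta_{ab}$. We use the following result
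\cite[Theorem 2.2]{LSY19}. It is stated there for diagonal $M$, which is no
restriction because $\Theta$ is orthogonally invariant.

\begin{theorem}[Landon, Sosoe, Yau]
\label{thm:LSY}
Let $M$ be a deterministic real symmetric $N\times N$ matrix with
$\|M\|\leq N^{O(1)}$, and let $m_M(z)=N^{-1}\tr(M-z)^{-1}$. Suppose that
$\im m_M(x+\ui\eta)\asymp1$ for $|x|\leq x_*$ and $\eta_*\leq\eta\leq10$. Suppose
also that, for some fixed $\epsilon>0$,
\begin{equation*}
 \eta_*\geq N^{\epsilon-1}\ ,\qquad x_*\leq N^{-\epsilon}\ ,\qquad
 N^\epsilon\eta_*\leq t\leq N^{-\epsilon}x_*^2\ .
\end{equation*}
Let $m_t$ be the Stieltjes transform solving $m_t(z)=m_M(z+t\,m_t(z))$, and put
$\rho_t=\pi^{-1}\im m_t(\ui0)$. Then the correlation functions of the eigenvalues
of $N\rho_t\,(M+\sqrt{t/N}\,\Theta)$ converge, against smooth compactly supported
test functions, to those of $\Sine$.
\end{theorem}

As $\Sine$ is determined by its correlation functions, this implies convergence
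in law.

\begin{proof}[Proof of Theorem~\ref{thm:RP}]
We write $\xi\prec y$, or $\xi=O_\prec(y)$, if for every $\epsilon>0$ the
probability of $|\xi|>\ell^\epsilon y$ decays faster than any power of $\ell$.
We use the weights $\Lambda=|d-x|+B$ with $|x|\leq g\ell^{3/4}$ and $B\geq g$. By
(b) and (c),
\begin{equation}
\label{Bsums}
 \tr\Lambda^{-1}\lesssim\log\ell\ ,\qquad\tr\Lambda^{-2}\lesssim B^{-1}\ .
\end{equation}
For a symmetric matrix with independent centred entries, the expectation of the
square is diagonal and contains the row sums of the variances. So \eqref{tropp}
gives
\begin{equation}
\label{XB}
 \|X\|_B\prec(g/B)^{1/2}\ ,
\end{equation}
and the same for any such Gaussian matrix with variances $O(g)$.

{\it Step 1: A smaller window.} We split the indices into
$S_1=\{a;\ |d_a|\leq g\ell\}$ and its complement $S_2$, with projectors
$\Pi_1,\Pi_2$. Let $N=|S_1|\asymp g\ell$. By \eqref{XB} with $x=0$ and $B=g\ell$,
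outside a negligible event the inverse $\mathsf R=A_{22}^{-1}$ exists and
$\||d|^{1/2}\mathsf R|d|^{1/2}\|\leq2$. Consequently
\begin{equation}
\label{Rbounds}
 \sum_c|\mathsf R_{cc}|\prec1\ ,\qquad\|\mathsf R\|_\HS\prec(g\ell)^{-1/2}\ .
\end{equation}
We claim that the spectra of $A$ and $A^\flat=A_{11}-X_{12}\mathsf RX_{21}$ are
$o(1)$-close. For $0<\tau\leq1$ consider the problem
$A\phi=\mu(\Pi_1+\tau\Pi_2)\phi$. If $|\mu|\leq g$, then
Lemma~\ref{lem:weight}(i) with $B=g\ell^{1/2}$ gives
$\|\Pi_2\phi\|^2\leq16\ell^{-1/2}\|\phi\|^2$. Along an analytic branch,
\begin{equation*}
 \frac{\ud\mu}{\ud\tau}=-\mu\,\frac{\|\Pi_2\phi\|^2}
 {\|\Pi_1\phi\|^2+\tau\|\Pi_2\phi\|^2}=O\bigl(\ell^{-1/2}|\mu|\bigr)\ .
\end{equation*}
As $\tau\to0$, the polynomial $\det(A-\mu(\Pi_1+\tau\Pi_2))$ converges to
$\det A_{22}\,\det(A^\flat-\mu)$. This proves the claim.

{\it Step 2: Splitting off a GOE matrix.} By (a), for a small constant $s_0>0$ we
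can write $X_{11}=X'+\sqrt{s_0g}\,\Theta$ with independent summands. Here $X'$
satisfies (a) with $s'_{\sigma\sigma'}=s_{\sigma\sigma'}-s_0>0$. Thus
\begin{equation}
 A^\flat=A'+\sqrt{s_0g}\,\Theta\ ,\qquad A'=d+X'-X_{12}\mathsf RX_{21}\ ,
\end{equation}
as matrices on $S_1$, and $A'$ is independent of $\Theta$. We shall show that,
with probability tending to one,
\begin{equation}
\label{locallaw}
 \im\tr(A'-z)^{-1}=2\rho\arctan(g\ell/\eta)+o(1)\ ,\qquad z=x+\ui\eta\ ,
\end{equation}
uniformly for $|x|\leq g\ell^{3/4}$ and $g\ell^{-1/20}\leq\eta\leq10N$. The
exceptional probabilities below decay faster than any power of $\ell$. By a net
argument it therefore suffices to treat a single $z$.

Given $A_{22}$, the matrix $X_{12}\mathsf RX_{21}$ has a diagonal mean $h$, with
$h_a=\sum_c\mathsf R_{cc}\Var X_{ac}$. Its entries have conditional variances
$O(g^2\|\mathsf R\|_\HS^2)$. By (a), \eqref{Rbounds} and \eqref{hyper},
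\begin{equation*}
 X_{12}\mathsf RX_{21}=h+\Xi\ ,\qquad h_a=h_\sigma+O_\prec(g/\ell)\ ,\qquad
 h_\sigma\prec g\ ,\qquad\Xi_{ab}\prec(g/\ell)^{1/2}\ ,
\end{equation*}
where $h_\sigma$ depends only on the class of $a$.

Let $G=(d-h+X'-z)^{-1}$ and $B=\eta\ell^{1/10}\geq g\ell^{1/20}$. Applying
\eqref{tropp} to the symmetric dilation gives
$\|\Lambda^{-1/2}X_{12}|d|^{-1/2}\|\prec(g/B)^{1/2}+\ell^{-1/2}$. Hence $X'$, $h$
and $X_{12}\mathsf RX_{21}$ all have $\|\cdot\|_B$-norm $o(1)$, and
Lemma~\ref{lem:weight}(ii) applies to both $G$ and $(A'-z)^{-1}$. With
\eqref{Bsums} and the resolvent identity we obtain
\begin{equation}
\label{diagsum}
 \sum_b|G_{bb}|\prec\ell^{1/10}
\end{equation}
and
\begin{equation}
\label{compare}
 \bigl|\tr(A'-z)^{-1}-\tr G\bigr|\lesssim\ell^{1/5}\,\|\Lambda^{-1}\|_\HS\,
 \|\Lambda^{-1/2}\Xi\Lambda^{-1/2}\|_\HS\prec\ell^{-3/10}\ .
\end{equation}

{\it Step 3: The density of states.} We keep $A_{22}$ fixed and let $\ez$ refer
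to $X'$. Put $m_\sigma=\sum_{a\in\sigma\cap S_1}G_{aa}$. As a function of
standard Gaussian variables, $m_\sigma$ has Lipschitz constant
$O(g^{1/2}N^{1/2}\eta^{-2})=O(\ell^{-7})$. Gaussian concentration gives
$m_\sigma-\ez m_\sigma\prec\ell^{-7}$. Since $\|G\|\leq1/\eta$, this bound and
\eqref{diagsum} also hold in the mean. Let
\begin{equation*}
 \omega_\sigma=g\sum_{\sigma'}s'_{\sigma\sigma'}\,\ez m_{\sigma'}\ ,\qquad
 \text{so that}\quad\im\omega_\sigma\geq0\ ,\quad\omega_\sigma\prec g\ell^{1/10}\ .
\end{equation*}
Gaussian integration by parts in $1=(d_a-h_a-z)G_{aa}+\sum_bX'_{ab}G_{ba}$ yields
\begin{equation*}
 1=(d_a-h_a-z)\,\ez G_{aa}-\sum_b\Var(X'_{ab})\,\ez G_{aa}G_{bb}
 -\sum_{b\neq a}\Var(X'_{ab})\,\ez G_{ab}^2\ .
\end{equation*}
The last sum is $O(g/\eta^2)$. For $a\in\sigma$ the first sum is
$\omega_\sigma\ez G_{aa}+O_\prec\bigl(g\eta^{-1}(\ell^{-7}+\ell^{-9/10})\bigr)$,
by (a) and \eqref{diagsum}. Replacing $h_a$ by $h_\sigma$ costs
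$O_\prec(g/(\ell\eta))$. Hence
\begin{equation*}
 \ez G_{aa}=\frac{1+O(\ell^{-1/2})}{d_a-z_\sigma}\ ,\qquad
 z_\sigma=z+h_\sigma+\omega_\sigma\ .
\end{equation*}
Here $\im z_\sigma\geq\eta$ and $z_\sigma=\ui\eta+o(g\ell)$. By (c),
$\sum_{a\in S_1}|d_a-z_\sigma|^{-1}\lesssim\log\ell$. Partial summation, using (c)
for the intervals with one end at $\re z_\sigma$, gives
\begin{equation*}
 \ez m_\sigma=\rho_\sigma\int_{-g\ell}^{g\ell}\frac{\ud u}{u-z_\sigma}+o(1)\ .
\end{equation*}
The imaginary part of the integral is $2\arctan(g\ell/\eta)+o(1)$. Together with
\eqref{compare} this proves \eqref{locallaw}.

{\it Step 4: Conclusion.} We condition on a matrix $A'$ that satisfies
\eqref{locallaw} and $\|A'\|\leq N^2$; both hold with probability tending to one.
Put $M=A'/N$ and $t=s_0g/N\asymp\ell^{-1}$. Then
$A^\flat=N(M+\sqrt{t/N}\,\Theta)$ and $m_M(z/N)=\tr(A'-z)^{-1}$. As $N$ is
comparable to a power of $\ell$, Theorem~\ref{thm:LSY} applies with
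$\eta_*\asymp\ell^{-21/20}$ and $x_*\asymp\ell^{-1/4}$.

It remains to identify $\rho_t$. Taking imaginary parts in the equation for $m_t$
and using the Cauchy--Schwarz inequality gives $|m_t|\leq t^{-1/2}$. For
$0<\eta\leq\eta_*$ the point $y(\eta)=\ui\eta+t\,m_t(\ui\eta)$ therefore has
modulus $O(\ell^{-1/2})$. Whenever $\im y(\eta)\geq\eta_*$, \eqref{locallaw} shows
that $\im m_t(\ui\eta)=\im m_M(y(\eta))=\pi\rho+o(1)$, and hence that
$\im y(\eta)\geq2\eta_*$. The former inequality holds at $\eta=\eta_*$, so by
continuity it holds for all smaller $\eta$. Thus $\rho_t=\rho+o(1)$.

The eigenvalue process of $\rho A^\flat$ therefore converges in law to $\Sine$.
By Step 1 the same is true for $\rho A$.
\end{proof}

\end{appendix}

{\small
\begin{thebibliography}{BGS84}

\bibitem[BG00]{BarGas00} F.~Barra and P.~Gaspard, \emph{On the level spacing
distribution in quantum graphs}, J. Stat. Phys. \textbf{101} (2000), 283--319.

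\bibitem[BG17]{BolGar17} J.~Bolte and G.~Garforth, \emph{Exactly solvable
interacting two-particle quantum graphs}, J. Phys. A \textbf{50} (2017), 105101.

\bibitem[BG26]{BerGnu26} G.~Berkolaiko and S.~Gnutzmann, \emph{Quantum graph
models of quantum chaos: an introduction and some recent applications},
arXiv:2604.12690.

\bibitem[BGS84]{BGS84} O.~Bohigas, M.-J.~Giannoni and C.~Schmit,
\emph{Characterization of chaotic quantum spectra and universality of level
fluctuation laws}, Phys. Rev. Lett. \textbf{52} (1984), 1--4.

\bibitem[BK13a]{BK13a} J.~Bolte and J.~Kerner, \emph{Quantum graphs with singular
two-particle interactions}, J. Phys. A \textbf{46} (2013), 045206.

\bibitem[BK13b]{BK13b} J.~Bolte and J.~Kerner, \emph{Quantum graphs with
two-particle contact interactions}, J. Phys. A \textbf{46} (2013), 045207.

\bibitem[GA04]{GnuAlt04} S.~Gnutzmann and A.~Altland, \emph{Universal spectral
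statistics in quantum graphs}, Phys. Rev. Lett. \textbf{93} (2004), 194101.

\bibitem[HL15]{HaiLab15} M.~Hairer and C.~Labb\'e, \emph{A simple construction of
the continuum parabolic Anderson model on $\mathbf R^2$}, Electron. Commun.
Probab. \textbf{20} (2015), no.~43.

\bibitem[Jan97]{Jan97} S.~Janson, \emph{Gaussian Hilbert spaces}, Cambridge
University Press, 1997.

\bibitem[KM16]{KerMue16} J.~Kerner and T.~M\"uhlenbruch, \emph{Two interacting
particles on the half-line}, J. Math. Phys. \textbf{57} (2016), 023509.

\bibitem[KS99]{KotSmi99} T.~Kottos and U.~Smilansky, \emph{Periodic orbit theory
and spectral statistics for quantum graphs}, Ann. Physics \textbf{274} (1999),
76--124.

\bibitem[KS09]{KilSto09} R.~Killip and M.~Stoiciu, \emph{Eigenvalue statistics
for CMV matrices: from Poisson to clock via random matrix ensembles}, Duke Math.
J. \textbf{146} (2009), 361--399.

\bibitem[Kuc04]{Kuc04} P.~Kuchment, \emph{Quantum graphs. I. Some basic
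structures}, Waves Random Media \textbf{14} (2004), S107--S128.

\bibitem[KVV12]{KVV12} E.~Kritchevski, B.~Valk\'o and B.~Vir\'ag, \emph{The
scaling limit of the critical one-dimensional random Schr\"odinger operator},
Comm. Math. Phys. \textbf{314} (2012), 775--806.

\bibitem[LSY19]{LSY19} B.~Landon, P.~Sosoe and H.-T.~Yau, \emph{Fixed energy
universality of Dyson Brownian motion}, Adv. Math. \textbf{346} (2019),
1137--1332.

\bibitem[Meh04]{Meh04} M.~L.~Mehta, \emph{Random matrices}, third ed., Elsevier,
2004.

\bibitem[MO26]{MalOsm26} A.~Maltsev and M.~Osman, \emph{Mesoscopic linear
statistics for two ensembles of random generalised quantum graphs},
arXiv:2607.02356.

\bibitem[Moy26]{Moy26} J.~Moy, \emph{Smooth spectral statistics of random
perturbations of Schr\"odinger operators near Anosov energy levels},
arXiv:2610.09869.

\bibitem[Ope26]{OAI26} OpenAI, \emph{GOE bulk universality for fixed-degree
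random regular graphs}, preprint (2026), github.com/openai/math.

\bibitem[RP60]{RosPor60} N.~Rosenzweig and C.~E.~Porter, \emph{``Repulsion of
energy levels'' in complex atomic spectra}, Phys. Rev. \textbf{120} (1960),
1698--1714.

\bibitem[RRV11]{RRV11} J.~Ram\'\i rez, B.~Rider and B.~Vir\'ag, \emph{Beta
ensembles, stochastic Airy spectrum, and a diffusion}, J. Amer. Math. Soc.
\textbf{24} (2011), 919--944.

\bibitem[Rud08]{Rud08} Z.~Rudnick, \emph{What is quantum chaos?}, Notices Amer.
Math. Soc. \textbf{55} (2008), 32--34.

\bibitem[Tit86]{Tit86} E.~C.~Titchmarsh, \emph{The theory of the Riemann
zeta-function}, second ed., Oxford University Press, 1986.

\bibitem[Tro12]{Tro12} J.~A.~Tropp, \emph{User-friendly tail bounds for sums of
random matrices}, Found. Comput. Math. \textbf{12} (2012), 389--434.

\bibitem[VV14]{ValVir14} B.~Valk\'o and B.~Vir\'ag, \emph{Random Schr\"odinger
operators on long boxes, noise explosion and the GOE}, Trans. Amer. Math. Soc.
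\textbf{366} (2014), 3709--3728.

\bibitem[Zyg74]{Zyg74} A.~Zygmund, \emph{On Fourier coefficients and transforms
of functions of two variables}, Studia Math. \textbf{50} (1974), 189--201.

\end{thebibliography}
}

\end{document}
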